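\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oD}{\overline{D}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}

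\title[The Hasse principle for tori]{The Hasse principle for algebraic tori over higher-dimensional fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Tate-Shafarevich group of a torus over a finitely generated field, taken with respect to a divisorial set of places, is known to be finite. We prove that it is trivial as soon as the field has transcendence degree at least 3 over its prime field. The same holds in degrees 1 and 2 for all groups of multiplicative type. In positive characteristic, the bound on the transcendence degree is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Much recent work has been devoted to carrying the arithmetic of linear algebraic groups over from global fields to an arbitrary finitely generated field $K$. Here the role of the primes is played by a {\it divisorial} set $V$, i.e. the set of discrete valuations given by the prime divisors of a normal integral scheme of finite type over $\Z$ with function field $K$. The dimension of such a {\it model} is the {\it Kronecker dimension} of $K$. It equals the transcendence degree of $K$ over its prime field in positive characteristic, and exceeds it by one in characteristic 0. Writing $K_v$ for the completion at $v$, one has the following conjecture (see \cite[Conjecture 2]{RR1}).

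\vskip2mm

\noindent {\bf Conjecture.} {\it For a reductive $K$-group $G$, the map
$$\theta_{G,V} \colon H^1(K,G) \longrightarrow \prod_{v \in V} H^1(K_v,G)$$
has finite fibers.}

\vskip2mm

For a commutative $K$-group $M$, we set
$$\Sha^i(M,V) = \ker\Big(H^i(K,M) \to \prod_{v \in V} H^i(K_v,M)\Big),$$
using flat cohomology if $M$ is not smooth. A.~Rapinchuk and I.~Rapinchuk \cite[Theorem 1.2]{RR1} settled the conjecture for tori by proving that $\Sha^1(T,V)$ is finite for every $K$-torus $T$. They also showed that the $n$-torsion of $\Sha^2(T,V)$ is finite for $n$ prime to $\mathrm{char}\,K$, and later \cite{RR2} that $\theta_{G,V}$ has finite fibers whenever $G^{\circ}$ is a torus. Over number fields, one cannot do better than finiteness. Our goal is to show that the failure of the Hasse principle for tori is confined to small dimensions.

\begin{thm}\label{T-Main}
Let $K$ be a finitely generated field of transcendence degree $\geq 3$ over its prime field, and let $V$ be a divisorial set of places of $K$. Then
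$$\Sha^1(M,V) = 0 \quad \text{and} \quad \Sha^2(M,V) = 0$$
for every $K$-group $M$ of multiplicative type, in particular for every $K$-torus.
\end{thm}

There is no restriction on the characteristic or on the torsion. For example, the Hasse norm theorem holds for {\it every} finite separable extension of such a field, and $\Br(K) \to \prod_{v \in V} \Br(K_v)$ is injective. In the opposite direction, we have

\begin{thm}\label{T-Sharp}
Let $K$ be a finitely generated field of Kronecker dimension $1$ or $2$. Then there is a $K$-torus $T$ such that $\Sha^1(T,V) \neq 0$ for every divisorial set $V$.
\end{thm}

Thus, for an infinite finitely generated field of characteristic $p>0$, the Hasse principle holds for all tori {\it if and only if} the transcendence degree is at least 3. In characteristic 0, the two theorems decide every case except transcendence degree 2, which we have not been able to settle (see Remark \ref{R-Open}). Our methods do not address the conjecture for general semisimple groups, but they do sharpen the result of \cite{RR2}.

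\begin{thm}\label{T-Disc}
Let $K$ be a finitely generated field of Kronecker dimension $\geq 4$, with a divisorial set of places $V$, and let $G$ be a linear algebraic $K$-group. Assume that $G^{\circ}$ is a torus, or that $\mathrm{char}\,K = 0$ and $G^{\circ}$ is solvable. Then $\theta_{G,V}$ is injective.
\end{thm}

Applied to normalizers of maximal tori, this shows that over such a field, two maximal $K$-tori of a reductive group that are conjugate over all $K_v$ are conjugate over $K$.

The closest earlier vanishing result known to us is due to Krashen, Lieblich, and Shin \cite{KLS}. They proved a local-global principle for Brauer classes on varieties over a base field that itself has transcendence degree $\geq 3$, so for function fields of transcendence degree $\geq 4$. The idea of deducing such a principle from a Lefschetz theorem appears there. For groups of multiplicative type defined over the base field, finiteness theorems with respect to geometric places were obtained by Harari and Szamuely \cite{HS} and by I.~Rapinchuk and Roy \cite{RRoy} (cf. Remark \ref{R-Geom}). The paper \cite{HS} also contains examples of nonvanishing over curves.

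The finiteness proof in \cite{RR1} rests on the finite generation of the unit group and the Picard group of a model of the splitting field. We show that a suitable {\it divisor} on this model has essentially the same units and Picard group. In \S\ref{S-Retr}, we explain why this suffices. Units are treated in \S\ref{S-Units}. The statement about Picard groups is of Noether-Lefschetz type (cf. \cite{RS}, \cite{Ji}), and in Kronecker dimension $\geq 4$ we derive it in \S\ref{S-Inf} from the specialization theorems of Andr\'e \cite{An} and Ambrosi \cite{Am}. The hardest case is that of a threefold over a finite field, where these theorems give nothing and parity can force extra Tate classes on a surface. We handle it in \S\ref{S-Fin} by computing monodromy with Katz's method of moments \cite{Ka2}, and then correcting all the parities at once by making the surface pass through suitable curves. Theorem \ref{T-Sharp} is proved in \S\ref{S-Sharp}.

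\section{Equivariant retractions: Proof of Theorems \ref{T-Main} and \ref{T-Disc}}\label{S-Retr}

In this section, we reduce both theorems to a statement about multiplicative groups. For $n > 1$, let $\Z_{(n)}$ be the ring of rational numbers with denominator prime to $n$. Let $L/K$ be a finite Galois extension with group $\Gamma$, and let $U \subset L^{\times}$ be a subgroup. We say that a discrete valuation $v$ of $K$ is {\it $(U,n)$-adapted} to $L/K$ if $L_w := L \otimes_K K_v$ is a field and there is a $\Gamma$-equivariant homomorphism
$$\psi \colon L_w^{\times} \longrightarrow L^{\times} \otimes \Z_{(n)} \quad \text{with} \quad \psi(u) = u \otimes 1 \ \text{ for all } u \in U.$$

\begin{thm}\label{T-Retr}
Let $K$ and $V$ be as in Theorem \ref{T-Main}, let $L/K$ be a finite Galois extension with group $\Gamma$, and let $U \subset L^{\times}$ be finitely generated.

\vskip1mm

\noindent {\rm (a)} If $K$ has Kronecker dimension $\geq 4$, then for every $n>1$, some $v \in V$ is $(U,n)$-adapted to $L/K$.

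\vskip1mm

\noindent {\rm (b)} Suppose that $K$ has transcendence degree $3$ over $\F_p$ and that $\Gamma$ is an $\ell$-group, for any prime $\ell$. Then there are a constant field extension $K'/K$ of degree prime to $\ell$ and a place of $K'$ above $V$ that is $(U,\ell)$-adapted to $LK'/K'$.
\end{thm}

Let us first see how this implies the main results.

\begin{proof}[Proof of Theorem \ref{T-Main}]
Choose an exact sequence $1 \to M \to T_0 \stackrel{\varphi}{\to} T_1 \to 1$, where $T_0$ is a quasi-trivial torus and $T_1$ is a torus. For every extension $F/K$, we have $H^1(F,M) = T_1(F)/\varphi(T_0(F))$, and this group is torsion. Suppose that $a \in T_1(K)$ represents an element of prime order $\ell$ in $\Sha^1(M,V)$. Let $L/K$ be a finite Galois extension splitting $T_0$ and $T_1$, and choose a finitely generated $U \subset L^{\times}$ with $a \in X_*(T_1) \otimes U$.

Over a separable extension of $K$ of degree prime to $\ell$, the class of $a$ remains nonzero (take norms). It also remains trivial at the places above $V$, which form a divisorial set. Passing to the fixed field of a Sylow $\ell$-subgroup and using Theorem \ref{T-Retr}, we may therefore assume that some $v \in V$ is $(U,\ell)$-adapted. Write $a = \varphi(y)$ with
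$$y \in T_0(K_v) = (X_*(T_0) \otimes L_w^{\times})^{\Gamma}.$$
Applying $\psi$, we get $a \otimes 1 = \varphi(\psi(y))$ with $\psi(y) \in T_0(K) \otimes \Z_{(\ell)}$. So the class of $a$ has order prime to $\ell$, a contradiction. Thus $\Sha^1(M,V) = 0$.

Next, $H^1(F, \mathrm{R}_{L/K}(\Gm)/\Gm)$ is functorially the kernel of $\Br(F) \to \Br(L \otimes_K F)$. Letting $L$ vary, we obtain $\Sha^2(\Gm,V) = 0$. The same is true over finite separable extensions of $K$, so $\Sha^2(T_0,V) = 0$ by Shapiro's Lemma. The exact sequences
$$0 \to H^1(F,T_1) \to H^2(F,M) \to H^2(F,T_0)$$
now give $\Sha^2(M,V) \simeq \Sha^1(T_1,V) = 0$, as in \cite[\S4]{RR1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Disc}]
By twisting, it suffices to show that a $G$-torsor $P$ with $P(K) = \emptyset$ has $P(K_v) = \emptyset$ for some $v \in V$. In characteristic 0, torsors under unipotent groups are trivial, so we may divide by the unipotent radical. Thus, we assume that $G^{\circ} = T$ is a torus.

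Choose a finite Galois extension $L/K$, with group $\Gamma$, that splits $T$ and over which all geometric components of $P$ are defined. The geometrically connected components of $P$ defined over $K$ are nontrivial $T$-torsors. They are given by finitely many cocycles $\Gamma \to X_*(T) \otimes L^{\times}$, whose values lie in $X_*(T) \otimes U$ for some finitely generated $U$. Take $n>1$ divisible by $|\Gamma|$, and let $v \in V$ be $(U,n)$-adapted. If one of these cocycles became trivial over $K_v$, then applying $\psi$ would show that its class vanishes in
$$H^1(\Gamma, T(L)) \otimes \Z_{(n)} = H^1(\Gamma,T(L)),$$
which is not the case. Any other connected component of $P$ has a field of constants $K_1$ with $K \subsetneq K_1 \subset L$. It has no $K_v$-point because $K_1 \otimes_K K_v$ is a field.
\end{proof}

Adapted places will be produced by the following lemma. Its proof uses a device familiar from the descent theory of Colliot-Th\'el\`ene and Sansuc \cite{CTS}.

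\begin{lemma}\label{L-Crit}
Let $Y$ be a smooth integral variety with function field $L$ on which $\Gamma$ acts freely, with $U \subset \cO(Y)^{\times}$. Let $E \subset Y$ be a smooth integral $\Gamma$-stable divisor such that
\begin{equation}\label{E-Good}
\cO(Y)^{\times} \otimes \Z_{(n)} \stackrel{\sim}{\longrightarrow} \cO(E)^{\times} \otimes \Z_{(n)} \quad \text{and} \quad \Pic(E) \otimes \Z_{(n)} = 0.
\end{equation}
Then the restriction $v$ to $K$ of the valuation $w$ defined by $E$ is $(U,n)$-adapted to $L/K$.
\end{lemma}

\begin{proof}
The extension $L_w/K_v$ is unramified with group $\Gamma$. Let $\kappa$ be the function field of $E$ and $\varpi \in K$ be a uniformizer. Sending $x$ to the residue of $x\varpi^{-w(x)}$ gives an equivariant homomorphism $L_w^{\times} \to \kappa^{\times}$ that extends $\cO(Y)^{\times} \to \cO(E)^{\times}$. Put $\Lambda = \Z_{(n)}$. By (\ref{E-Good}), there is an exact sequence
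$$0 \to \cO(Y)^{\times} \otimes \Lambda \to \kappa^{\times} \otimes \Lambda \to \mathrm{Div}(E) \otimes \Lambda \to 0.$$
The last term is a direct sum of modules $\Lambda[\Gamma/H]$, and
$$\mathrm{Ext}^1_{\Lambda[\Gamma]}(\Lambda[\Gamma/H], L^{\times} \otimes \Lambda) = H^1(H,L^{\times}) \otimes \Lambda = 0$$
by Hilbert's Theorem 90. Hence $\cO(Y)^{\times} \otimes \Lambda \to L^{\times} \otimes \Lambda$ extends equivariantly to $\kappa^{\times} \otimes \Lambda$. Composing the two maps gives $\psi$.
\end{proof}

\section{Units on hypersurface sections}\label{S-Units}

In this section, we show that for a general hypersurface section $E$ of large degree, condition (\ref{E-Good}) follows once $\Pic(E)$ is torsion. The following notations will be in force through \S\ref{S-Fin}.

Let $k$ be a finitely generated field, and $\oX$ be a smooth projective geometrically integral threefold over $k$ with a very ample sheaf $\cO(1)$. Let $X \subset \oX$ be a dense open subset and $\pi \colon Y \to X$ be a finite \'etale cover with $Y$ integral. Let $B \subset \oX \setminus X$ be a smooth projective curve, possibly empty or disconnected. We view
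$$W = H^0(\oX, \mathcal{I}_B(e))$$
as an affine space. For $f \in W$, we denote by $\oD_f \subset \oX$ the zero scheme of $f$, and put $E_f = \pi^{-1}(\oD_f \cap X)$.

We always take $e$ so large that $W$ generates $\mathcal{I}_B(e)$, defines an immersion of $\oX \setminus B$, and takes arbitrary values at any 1000 distinct geometric points of $X$. A general $\oD_f$ is then smooth. Off $B$, this is Bertini's theorem. Along $B$, it holds because $df$ is a general section of a globally generated bundle of rank 2 on a curve.

The first lemma is Deligne's weak Lefschetz theorem (cf. the appendix to \cite{Ka1}).

\begin{lemma}\label{L-Weak}
Let $\ell \neq \mathrm{char}\,k$ be a prime. For all geometric points $f$ of a dense open subset of $W$, the geometric cohomology of the pair $(Y,E_f)$ with coefficients in $\F_{\ell}$, and hence in $\Q_{\ell}$, vanishes in degrees $\leq 2$.
\end{lemma}

\begin{proof}
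We work over $\bar{k}$. The map $\iota \colon Y \to \mathbb{P}$ to projective space defined by $W$ is quasi-finite, so $R\iota_*\F_{\ell}$ lies in perverse degrees $\geq 3$. By Artin's vanishing theorem \cite[\S4.1]{BBD}, its compactly supported cohomology on the complement of a hyperplane vanishes in degrees $\leq 2$. By the smooth and generic base change theorems, applied to the universal hyperplane, $R\iota_*$ commutes with restriction to a general hyperplane.
\end{proof}

Thus, restriction to $E_f$ is bijective on the geometric $H^0$ and $H^1$, and injective on $H^2$. For $\ell = \mathrm{char}\,k$, we use differential forms.

\begin{lemma}\label{L-p}
Suppose that $\mathrm{char}\,k = p > 0$. There is an integer $e_0$ with the following property. If $\oD \in |\cO(e)|$ is smooth and meets $X$, with $e \geq e_0$, and $E = \pi^{-1}(\oD \cap X)$, then $H^1(Y,\mu_p) \to H^1(E,\mu_p)$ is bijective. If $k$ is finite, the same $e_0$ works over all finite extensions of $k$.
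\end{lemma}

\begin{proof}
Let $\Omega^j$ denote differential forms over $\F_p$. Smooth $k$-varieties are localizations of smooth $\F_p$-varieties, so these sheaves are locally free of finite rank. Moreover, $H^1(-,\mu_p)$ is the group of closed 1-forms fixed by the Cartier operator $C$ (see \cite[Ch. III, \S4]{Mi}). We call these forms logarithmic; generically, they have the shape $dg/g$.

Let $\mathcal{A}$ be the integral closure of $\cO_{\oX}$ in $k(Y)$ and $\mathcal{J}$ be the ideal of $\oX \setminus X$. Using the trace form, we regard
$$A^j_m = \Hom(\mathcal{J}^m\mathcal{A}, \Omega^j_{\oX}) \quad \text{and} \quad A^j_m(\oD) = \Hom(\mathcal{J}^m\mathcal{A}, \Omega^j_{\oD})$$
as finite-dimensional $k$-subspaces of $H^0(Y,\Omega^j)$ and $H^0(E,\Omega^j)$. The increasing union of the $A^j_m$ is all of $H^0(Y,\Omega^j)$.

We claim that a logarithmic form $dg/g$ on $E$ lies in $A^1_1(\oD)$. It suffices to check this at the local ring $R$ of a codimension one point of $\oD$ outside $X$. Let $R'$ be the integral closure of $R$ in the ring of rational functions on $E$. A local section $a$ of $\mathcal{J}\mathcal{A}$ restricts to an element of the Jacobson radical of $R'$, so $a\,dg/g \in \Omega^1_{R'}$. Now the trace maps $\Omega^1_{R'}$ into $\Omega^1_R$. Indeed, for forms of top degree this is duality for the finite flat extension $R'/R$, and the case of 1-forms follows by taking wedge products with forms on $R$. This proves the claim. In the same way, logarithmic forms on $Y$ lie in $A^1_1$.

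The operators $d$ and $C$ are semilinear over $k^p$, and $[k:k^p] < \infty$. So there is an $m \geq 1$ such that $d$ maps $A^1_1$ into $A^2_m$, and $C$ maps the closed forms in $A^1_1$ into $A^1_m$. By Serre vanishing and duality, $H^i(\oX,\Omega^j(-s)) = 0$ for $i \leq 2$ and $s \gg 0$. Consider the exact sequences
$$0 \to \Omega^j_{\oX}(-e) \to \Omega^j_{\oX} \to \Omega^j_{\oX}|_{\oD} \to 0, \qquad 0 \to \Omega^{j-1}_{\oD}(-e) \to \Omega^j_{\oX}|_{\oD} \to \Omega^j_{\oD} \to 0.$$
They show that for fixed $b$ and large $e$, the map $H^0(\Omega^j_{\oX}(b)) \to H^0(\Omega^j_{\oD}(b))$ is bijective for $j=1$ and injective for $j=2$. Presenting $\mathcal{J}\mathcal{A}$ and $\mathcal{J}^m\mathcal{A}$ by sums of sheaves $\cO(-b)$, we find $e_0$ such that for $e \geq e_0$, the map $A^1_1 \to A^1_1(\oD)$ is bijective and the maps $A^j_m \to A^j_m(\oD)$, $j = 1,2$, are injective.

A logarithmic form on $E$ therefore extends uniquely to some $\omega \in A^1_1$. The two injectivity statements give first $d\omega = 0$ and then $C\omega = \omega$. This proves bijectivity. If $k$ is finite, all these constructions commute with extension of $k$.
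\end{proof}

\begin{prop}\label{P-Units}
Fix $n>1$. For $e$ large, there is a dense open $S \subset W$ such that for $f \in S(k)$, the surface $E_f$ is smooth and integral, and satisfies {\rm (\ref{E-Good})} provided that $\Pic(Y) \otimes \Z_{(n)} = 0$ and $\Pic(E_f)$ is torsion. If $k$ is finite, the same $e$ and $S$ work over every finite extension of $k$ over which $Y$ remains integral.
\end{prop}

\begin{proof}
Choose $S$ so that the $\oD_f$ are smooth and Lemma \ref{L-Weak} applies to one auxiliary prime and to all $\ell \mid n$ other than $\mathrm{char}\,k$. Then $E = E_f$ is integral and has the same field of constants $k_Y$ as $Y$. For all primes $\ell \mid n$, the map $H^1(Y,\mu_{\ell}) \to H^1(E,\mu_{\ell})$ is bijective, either by Lemma \ref{L-Weak} and the Hochschild-Serre spectral sequence, or by Lemma \ref{L-p}. As $\Pic(Y)[\ell] = 0$, the Kummer sequence shows that $\Pic(E)[\ell] = 0$ and $\cO(Y)^{\times}/\ell \simeq \cO(E)^{\times}/\ell$. Finally, $\cO(Y)^{\times}/k_Y^{\times}$ and $\cO(E)^{\times}/k_Y^{\times}$ are free abelian groups of finite rank, so (\ref{E-Good}) follows.
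\end{proof}

\section{Picard groups of hypersurface sections: Proof of Theorem \ref{T-Retr}(a)}\label{S-Inf}

It remains to find a surface $E_f$ with torsion Picard group. We begin with a construction valid for any $k$. Fix a prime $\lambda \neq \mathrm{char}\,k$, and shrink $S$ so that Lemma \ref{L-Weak} holds for $\lambda$ on $S$.

Let $\cE \subset Y \times W$ be the total space of the family $(E_f)$, and $\eta$ be the generic point of $W$. Over the perfect closure of $k(\eta)$, normalize $\oD_{\eta}$ in the function field of $E_{\eta}$ and take the minimal resolution. Spreading out and shrinking $S$, we obtain a finite radicial surjection $S' \to S$, with $S'$ smooth over a finite purely inseparable extension of $k$, and a smooth projective family $Z \to S'$ containing $\cE \times_W S'$ as a fiberwise dense open subset. Finite radicial surjections change neither \'etale cohomology nor $\Pic \otimes \Q$, and we identify the points of $S$ and $S'$. Let $\cH$ be the lisse sheaf on $S$ with stalks $H^2(Z_{\bar{f}},\Q_{\lambda}(1))$. Since $\cE$ is a vector bundle over $Y$, we have

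\vskip2mm

\noindent $(*)$ \ {\it If $\Pic(Y)$ is torsion, then so is $\Pic(\cE \times_W S')$.}

\vskip2mm

We will use the following theorem, proved by Andr\'e \cite{An} in characteristic 0 and by Ambrosi \cite[\S1.4]{Am} in positive characteristic, for any smooth projective family over a smooth geometrically connected variety over a finitely generated field.

\begin{thm}\label{T-AA}
If the absolute Galois group of a point $f \in S$ has the same image in $\mathrm{GL}(\cH_{\bar{f}})$ as $\pi_1(S)$, then specialization identifies the Galois invariants of $\mathrm{NS}(Z_{\bar{\eta}}) \otimes \Q$ with those of $\mathrm{NS}(Z_{\bar{f}}) \otimes \Q$.
\end{thm}

\begin{prop}\label{P-Inf}
If $k$ is infinite and $\Pic(Y)$ is torsion, then $\Pic(E_f)$ is torsion for some $f \in S(k)$.
\end{prop}

\begin{proof}
The field $k$ is Hilbertian, and the image of $\pi_1(S)$ has open Frattini subgroup. Hence some $f \in S(k)$ satisfies the hypothesis of Theorem \ref{T-AA} (see \cite[\S10.6]{Se}). Over the perfect closure of $k$, every element of $\Pic(Z_f) \otimes \Q$ is then the sum of a class coming from $Z$ and an algebraically trivial class. The first summand vanishes in $\Pic(E_f) \otimes \Q$ by $(*)$.

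For the second, let $\widetilde{Y}$ be a smooth projective compactification of the threefold $Y$ over the perfect closure of $k$ (see \cite{CP} in positive characteristic). The rational map $Z_f \dashrightarrow \widetilde{Y}$ induces a homomorphism of Picard varieties. The geometric groups $H^1(\widetilde{Y},\Q_{\lambda})$ and $H^1(Z_f,\Q_{\lambda})$ are the weight one parts of $H^1(Y,\Q_{\lambda})$ and $H^1(E_f,\Q_{\lambda})$, so this homomorphism is an isogeny by Lemma \ref{L-Weak}. Therefore, the second summand comes from $\Pic(\widetilde{Y}) \otimes \Q$, and its restriction to $E_f$ comes from $\Pic(Y) \otimes \Q = 0$. Since line bundles on $E_f$ extend to $Z_f$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Retr}(a)]
Let $x_1, \dots, x_d$ be a separating transcendence basis of $K$ over its prime field, and let $k$ be the subfield generated by $x_4, \dots, x_d$. By our assumption, $k$ is infinite. Take $\oX = \mathbb{P}^3_k$, with function field $k(x_1,x_2,x_3)$, and $B = \emptyset$. Let $Y$ be the normalization in $L$ of an open subset $X \subset \oX$. For $X$ small enough, $Y \to X$ is \'etale, $U \subset \cO(Y)^{\times}$, and all prime divisors of $Y/\Gamma$ define places in $V$. As $\Pic(Y)$ is finitely generated \cite{Kahn}, we can also arrange that $\Pic(Y) = 0$. Now apply Propositions \ref{P-Inf} and \ref{P-Units} and Lemma \ref{L-Crit}.
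\end{proof}

\begin{remark}\label{R-Geom}
The place just constructed is trivial on $k$. Choosing the $x_i$ suitably, we see that Theorem \ref{T-Main} also holds when $V$ is the set of {\it geometric} places of a smooth integral variety of dimension $\geq 3$ over an infinite finitely generated field. In these dimensions, the groups shown to be finite in \cite{RRoy} are therefore trivial.
\end{remark}

\section{Threefolds over finite fields: Proof of Theorem \ref{T-Retr}(b)}\label{S-Fin}

In this section, $k = \F_q$ and $\pi \colon Y \to X$ is Galois with group $\Gamma$. We freely use Deligne's theorems on weights and on the semisimplicity of geometric monodromy \cite{De}.

By Lemma \ref{L-Weak}, the group $H^2(Y_{\bar{k}},\Q_{\lambda}(1))$ embeds into $H^2(E_{\bar{\eta}},\Q_{\lambda}(1))$. Its preimage in $\cH_{\bar{\eta}}$ defines a lisse subsheaf $\cN \subset \cH$, and we set
$$\cV = \cH/\cN.$$
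This is a pure sheaf of weight 0 with an action of $\Gamma$. The kernel $\cN_0$ of restriction to $E_{\bar{\eta}}$ is spanned by the classes of the curves in $Z_{\bar{\eta}} \setminus E_{\bar{\eta}}$, and $\cN/\cN_0$ is geometrically constant. By semisimplicity, $\cN$ has finite geometric monodromy.

Our substitute for Proposition \ref{P-Inf} is the following statement. The passage to crystalline cohomology in its proof follows Ambrosi \cite{Am}.

\begin{prop}\label{P-Fin}
Suppose that $\Pic(Y)$ is torsion, and that $f \in S(k)$ is such that the Frobenius $\Fr_f$ has no eigenvalue $1$ on $\cV$. Then $\Pic(E_f)$ is torsion.
\end{prop}

\begin{proof}
Consider the open subgroup of $\pi_1(S')$ topologically generated by $\Fr_f$ and the kernel of the geometric fundamental group acting on $\cN$. It defines a geometrically connected finite \'etale cover $S'' \to S'$, with a rational point above $f$, on which $\cN$ is geometrically constant. By assumption, the generalized 1-eigenspace of $\Fr_f$ on $\cH$ lies in $\cN$. So the eigenvalue 1 has the same multiplicity on $H^0(S''_{\bar{k}},\cH)$ as on $\cH_{\bar{f}}$.

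The groups $H^2_{\mathrm{crys}}(Z_t)(1) \otimes \Q$ are the fibers of an overconvergent $F$-isocrystal $\cH_p$ on $S''$ (see \cite{Am}). By \cite{KM}, it has the same Frobenius characteristic polynomials as $\cH$. For both objects, the Frobenius eigenvalues on the geometric $H^0$ are determined, with multiplicities, by the poles of the $L$-function of the dual on the circle of radius $q^{-\dim S}$. This follows from the trace formula, Poincar\'e duality, and the weight estimates of \cite{De} and \cite{Ke}. Consequently, the generalized 1-eigenspace in the fiber of $\cH_p$ at $f$ consists of values of horizontal sections.

By Morrow's theorem \cite[Theorem 1.4]{Mo}, a class $z \in \Pic(Z_f) \otimes \Q$ whose crystalline Chern class extends to a horizontal section is homologous to the restriction of some $\tilde{z} \in \Pic(Z \times_{S'} S'') \otimes \Q$. We have just seen that this applies to every $z$. Numerically trivial line bundles over $\bar{k}$ are torsion, so $\tilde{z}$ restricts to $z$.

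Let $c \in \cN_{\bar{f}}$ be the $\lambda$-adic class of $z$. The norm of $\tilde{z}$ is an element of $\Pic(Z) \otimes \Q$ whose class at $\bar{f}$ is a sum of translates of $c$ under geometric monodromy. Each translate is congruent to $c$ modulo $\cN_0$, while the class of the norm lies in $\cN_0$ by $(*)$. Hence $c$ lies in $\cN_0$. It follows that over $\bar{k}$, the class $z$ is numerically equivalent, and thus equal, to a rational combination of curves lying outside $E_f$. So $z$ vanishes in $\Pic(E_f) \otimes \Q$.
\end{proof}

To find such a point $f$, we need the monodromy of $\cV$. Let $g \colon \cE \to W$ be the projection, and let $S^+ \subset W$ be the largest open set on which all the $R^ig_!\Q_{\lambda}$ are lisse. We may assume that $S \subset S^+$. The quotient $H^2(E_{\bar{\eta}},\Q_{\lambda}(1))/H^2(Y_{\bar{k}},\Q_{\lambda}(1))$ has weights $\geq 0$, and its part of weight 0 is $\cV_{\bar{\eta}}$. Dualizing Lemma \ref{L-Weak} at the generic point, we see that $\cV$ extends to a lisse sheaf on $S^+$, and that
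\begin{equation}\label{E-Groth}
\sum_i (-1)^i [R^ig_!\Q_{\lambda}(1)] - \sum_i (-1)^i [H^i_c(Y_{\bar{k}},\Q_{\lambda}(2))] = [\cV^{\vee}] + (\text{terms of weight} \leq -1)
\end{equation}
in the Grothendieck group of lisse sheaves on $S^+$ with $\Gamma$-action.

We extend scalars to $\overline{\Q}_{\lambda} \simeq \mathbb{C}$. Fix a component $Y_0$ of $Y_{\bar{k}}$. Its stabilizer $\Gamma_0$ is normal in $\Gamma$, with cyclic quotient. For an irreducible representation $\sigma$ of $\Gamma_0$, let $\cV_{\sigma}$ be the multiplicity space of $\sigma$ in the summand of $\cV$ that belongs to $Y_0$. Let $\bG$ be the Zariski closure of the geometric monodromy group of $\cV$. Its identity component $\bG^{\circ}$ is semisimple.

\begin{prop}\label{P-Mono}
The $\bG$-modules $\cV_{\sigma}$ are irreducible of dimension $>8$, and $\cV_{\sigma^{\vee}} \simeq \cV_{\sigma}^{\vee}$. The group $\bG^{\circ}$ has one almost simple factor $\bG_{\sigma}$ for each set $\{\sigma,\sigma^{\vee}\}$. This factor acts trivially on $\cV_{\tau}$ for $\tau \not\simeq \sigma,\sigma^{\vee}$. Its image on $\cV_{\sigma}$ is $\mathrm{SL}$ if $\sigma \not\simeq \sigma^{\vee}$, and is $\mathrm{SO}$ or $\mathrm{Sp}$ otherwise.
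\end{prop}

\begin{proof}
Let $\F_Q$ run through the finite fields over which $Y_0$ is defined. By (\ref{E-Groth}) and the trace formula, the trace of $\Fr_f$ on $\cV_{\sigma}^{\vee}$ at $f \in S(\F_Q)$ equals $\xi_{\sigma}(f) + O(Q^{-1/2})$, where
$$\xi_{\sigma}(f) = Q^{-1} \sum_{x \in X(\F_Q)} \big(\mathbf{1}_{f(x)=0} - Q^{-1}\big)\, t_{\sigma}(x)$$
and $t_{\sigma}$ is the trace function of the corresponding irreducible summand of the local system defined by $Y_0 \to X$. By Chebotarev's theorem, $Q^{-3}\sum_x t_{\sigma}(x)t_{\tau}(x)$ tends to 1 if $\tau \simeq \sigma^{\vee}$ and to 0 otherwise.

For $f$ uniformly distributed in $W(\F_Q)$, any 1000 of the events $f(x) = 0$ are independent, each with probability $Q^{-1}$. So the $\xi_{\sigma}$ have mean zero, the mean of $\xi_{\sigma}\xi_{\tau}$ has the limit just computed, and the joint cumulants of order $j$ are $O(Q^{2-j})$ for $3 \leq j \leq 1000$. Hence, for $j \leq 1000$, the mean of $\xi_{\sigma_1}\cdots\xi_{\sigma_j}$ tends to the number $\nu(\sigma_1,\dots,\sigma_j)$ of partitions of $\{1,\dots,j\}$ into pairs $\{a,b\}$ with $\sigma_a \simeq \sigma_b^{\vee}$. The complement of $S(\F_Q)$ has density $O(Q^{-1})$. By the Cauchy-Schwarz inequality, the mean over $S(\F_Q)$ has the same limit for $j \leq 500$.

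On the other hand, for a pure lisse sheaf of weight 0 on $S$, the upper limit of the absolute value of the mean trace is the dimension of the geometric invariants. Thus,
$$\dim\, (\cV_{\sigma_1} \otimes \cdots \otimes \cV_{\sigma_j})^{\bG} = \nu(\sigma_1,\dots,\sigma_j) \quad \text{for } j \leq 500.$$
Since $\xi_{\sigma^{\vee}} = \overline{\xi_{\sigma}}$, the same formula holds with any of the factors $\cV_{\sigma^{\vee}}$ replaced by $\cV_{\sigma}^{\vee}$. The case $j=2$ gives irreducibility and duality. The case $j = 500$ gives $(\dim \cV_{\sigma})^{500} \geq 250! > 8^{500}$.

The case $j=8$ shows that $\mathrm{End}_{\bG}(\cV_{\sigma}^{\otimes 4})$ has dimension 24 if $\sigma \not\simeq \sigma^{\vee}$ and 105 otherwise. These are the values for the ambient group $\mathrm{GL}$, respectively $\mathrm{O}$ or $\mathrm{Sp}$. By a theorem of Guralnick and Tiep \cite[Theorem 1.4]{GT}, in dimension $>6$, a closed subgroup of one of these groups with reductive identity component and with this property contains the derived group. This determines the image of $\bG^{\circ}$ on $\cV_{\sigma}$.

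In particular, exactly one almost simple factor of $\bG^{\circ}$ acts nontrivially on $\cV_{\sigma}$. If the same factor acts nontrivially on $\cV_{\tau}$, then its Lie algebra and the scalars are common $\bG$-summands of $\mathrm{End}(\cV_{\sigma})$ and $\mathrm{End}(\cV_{\tau})$. Then $\nu(\sigma,\sigma^{\vee},\tau,\tau^{\vee}) \geq 2$, which forces $\tau \simeq \sigma$ or $\sigma^{\vee}$.
\end{proof}

For $f \in S^+(k)$, let $\chi_f$ be the character of $\Gamma$ on the generalized 1-eigenspace of $\Fr_f$ on $\cV$. The next lemma shows that only the parity of $\chi_f$ matters.

\begin{lemma}\label{L-Cheb}
Suppose that for some $f_0 \in S^+(k)$, every irreducible character occurs in $\chi_{f_0}$ with even multiplicity. Then for every $N \geq 1$, there is a closed point $f \in S$ of degree $\equiv 1 \pmod N$ such that $\Fr_f$ has no eigenvalue $1$ on $\cV$.
\end{lemma}

\begin{proof}
Write $\phi = \Fr_{f_0}$. It suffices to show that the elements of $\phi\bG^{\circ}$ without eigenvalue 1 form a nonempty set. Indeed, this set is Zariski-open, so it then contains the image of an element of $\pi_1(S)$ of degree 1, and Chebotarev's theorem applies. As $\phi\bG^{\circ}$ is irreducible, we may treat each space $\Hom_{\Gamma}(\rho,\cV)$, with $\rho$ irreducible, separately.

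Since $\Gamma/\Gamma_0$ is cyclic, $\rho|_{\Gamma_0}$ is a sum of distinct irreducibles $\sigma_1, \dots, \sigma_m$. Accordingly, $\Hom_{\Gamma}(\rho,\cV) = \bigoplus \cV_{\sigma_i}$, and $\phi$ permutes these summands cyclically. For $\gamma \in \bG_{\sigma_1}$, the multiplicity of 1 as an eigenvalue of $\phi\gamma$ on this sum equals its multiplicity for $(\phi\gamma)^m$ on $\cV_{\sigma_1}$. Let $\Sigma \subset \mathrm{GL}(\cV_{\sigma_1})$ be the set of the latter operators.

If $\sigma_1^{\vee}$ is not among $\sigma_2, \dots, \sigma_m$, then $\Sigma$ consists of the operators $\phi^m\gamma$. So either $\Sigma$ is a coset of $\mathrm{SL}$, and we are done, or $\Sigma = c\Sigma_0$, where $c$ is a scalar and $\Sigma_0$ is $\mathrm{Sp}$, $\mathrm{SO}$, or $\mathrm{O} \setminus \mathrm{SO}$.

Otherwise, $m$ is even and $\phi^{m/2}$ interchanges $\cV_{\sigma_1}$ and its dual, say by matrices $b$ and $b'$ in dual bases. It normalizes the group of pairs $(\gamma, {}^t\gamma^{-1})$ with $\gamma \in \mathrm{SL}$, which forces $b' = c\cdot{}^tb^{-1}$ for a scalar $c$. Then $(\phi\gamma)^m$ acts as $c\cdot{}^t(b\gamma)^{-1}(b\gamma)$. So $\Sigma = c\Sigma_0$ with $\Sigma_0 = \{{}^ta^{-1}a : a \in \mathrm{GL}\}$.

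In each case, there is a subset $\Phi \subset \{1,-1\}$ such that the spectra of the elements of $\Sigma_0$ are precisely the multisets consisting of $\Phi$ and arbitrary pairs $z_i, z_i^{-1}$. For the last $\Sigma_0$, this holds because ${}^ta^{-1}a$ has determinant 1 and is conjugate to its inverse, while antidiagonal $2 \times 2$ blocks produce arbitrary pairs. If $1 \in c\Phi$, then $c = \pm 1$ and the multiplicity of 1 is odd throughout $\Sigma$, contrary to our assumption. So $1 \notin c\Phi$, and a general choice of the $z_i$ avoids the eigenvalue 1.
\end{proof}

For a $k$-variety $P$ with $\Gamma$-action, let $\chi^{(j)}(P)$ be the virtual character of $\Gamma$ on the generalized $q^j$-eigenspace of Frobenius on $\sum (-1)^i H^i_c(P_{\bar{k}},\Q_{\lambda})$.

\begin{lemma}\label{L-Perm}
For $f \in S^+(k)$, we have $\chi_f = \chi^{(1)}(E_f) - \chi^{(2)}(Y)$. If $\Gamma$ is an $\ell$-group, then $\chi_f$ is an integral linear combination of the permutation characters $\mathrm{Ind}_H^{\Gamma}\mathbf{1}$.
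\end{lemma}

\begin{proof}
By Proposition \ref{P-Mono}, $\cN$ is the space of invariants of the connected geometric monodromy group of $\cH$. So the cup product is nondegenerate on $\cN$, and $\cV \simeq \cN^{\perp}$ carries a nondegenerate symmetric form invariant under $\Gamma$ and $\pi_1(S^+)$. In particular, $\cV \simeq \cV^{\vee}$, and the formula follows from (\ref{E-Groth}).

The generalized 1-eigenspace of an isometry is nondegenerate. Hence every symplectic irreducible character occurs in $\chi_f$ with even multiplicity. Furthermore, for $\gamma \in \Gamma$ and $m \geq 1$, the alternating trace of $\gamma\Fr^m$ on $H^*_c(P_{\bar{k}},\Q_{\lambda})$ is an integer, namely the number of points on a twist of $P$. By the linear independence of the sequences $(\beta^m)_{m \geq 1}$, the values of $\chi^{(j)}(P)$ are fixed by all automorphisms of $\overline{\Q}_{\lambda}$. So $\chi_f$ is rational-valued.

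By Roquette \cite{Ro}, an irreducible character of an $\ell$-group has Schur index 2 over $\Q$ if it is symplectic, and 1 otherwise. Thus $\chi_f$ is the character of a $\Q[\Gamma]$-module. By the theorem of Ritter \cite{Ri} and Segal \cite{Seg}, every such character of an $\ell$-group is a virtual permutation character.
\end{proof}

We will cancel these permutation characters modulo 2 by imposing base curves.

\begin{lemma}\label{L-Curves}
After blowing up finitely many closed points of $\oX$ in succession and deleting finitely many points from $X$, one can find disjoint smooth integral projective curves $B_H \subset \oX$, one for each conjugacy class of subgroups $H \subset \Gamma$, such that:

\vskip1mm

\noindent {\rm (i)} the irreducible components of $\pi^{-1}(B_H \cap X)$ form the $\Gamma$-set $\Gamma/H$;

\vskip1mm

\noindent {\rm (ii)} for large $e$, a general $f \in H^0(\oX,\cO(e))$ vanishing on all the $B_H$ belongs to the set $S^+$ attached to the complete linear system $H^0(\oX,\cO(e))$.
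\end{lemma}

\begin{proof}
Let $K$ and $L$ be the function fields of $X$ and $Y$. Given $H$, choose a primitive element $u_1$ of $L^H/K$ with $du_1 \neq 0$, and complete it by $u_0,u_2 \in K$ to a separating transcendence basis of $L^H$. By Hilbert's irreducibility theorem, we can specialize $(u_1,u_2)$ to a point of $k(u_0)^2$, outside any given proper closed subset, so that the fiber in $Y$ is a single point $y$. This is the generic point of an $H$-stable curve. Since $u_1(y) \in k(u_0)$, the images of $y$ in $Y/H$ and in $X$ have the same residue field. So the stabilizer of $y$ is exactly $H$. Let $B_H$ be the closure of $\pi(y)$. By blowing up points, we make these curves smooth and disjoint, and we delete from $X$ the points blown up. Let $B_*$ be the union of the $B_H$.

Next, we simplify the cover near each geometric point $x$ of $B_* \setminus X$. Let $R$ be the strict henselization of $\oX$ at $x$, with parameters $s,y_1,y_2$ such that $B_*$ is given by $y_1 = y_2 = 0$. There is an element $h \in R$, not vanishing identically on $B_*$, such that $\mathrm{Spec}\,R[1/h]$ maps to $X$ and the cover is given there by a monic polynomial $P \in R[t]$. Let $P_0$ be the reduction of $P$ modulo $(y_1,y_2)$, whose coefficients we view in the henselization of $\bar{k}[s]$ at the origin. Let $a$ and $c$ be the orders in $s$ of $h|_{B_*}$ and of the discriminant of $P_0$.

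Blow up $x$, then the point of the strict transform of $B_*$ above $x$, and so on, $m > \max(a,2c)$ times in all. The new strictly henselian ring $R'$ has parameters $s, y_1/s^m, y_2/s^m$. In it, $h$ is $s^a$ times a unit, and $P \equiv P_0 \pmod{s^m}$. By Hensel's lemma, $P$ has a root in $R'[t]/(P_0)$ congruent to $t$ modulo $s$, so $R'[t]/(P) \simeq R'[t]/(P_0)$. Thus, we may assume that \'etale locally at each point of $B_* \setminus X$, the complement of $X$ is given by $s=0$, the cover is pulled back from the punctured $s$-line, and $B_*$ is transversal to $s=0$.

Now work over $\bar{k}$. Let $\mathcal{F}$ be the extension by zero of $\pi_*\F_{\lambda}$ to $\oX$, and let $C \subset T^*\oX$ be its singular support. By Beilinson \cite[Theorems 1.3 and 1.4]{Be}, $C$ is a closed conical set of dimension 3 whose formation commutes with smooth pullback. Over $X$, it is the zero section. Suppose that
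\begin{equation}\label{E-Trans}
df(x) \notin C \quad \text{for all } x \in \oD_f.
\end{equation}
Then the two projections of the universal hypersurface, to $\oX$ and to $H^0(\oX,\cO(e))$, form a $C$-transversal pair near $\oD_f$. By the definition of $C$, the second projection is locally acyclic there relative to $\mathcal{F}$. It is also proper, so the direct images of $\mathcal{F}$ are lisse near $f$. The same follows, on the same neighborhood, with coefficients $\Z/\lambda^i$ for all $i$. Hence $f \in S^+$.

It remains to check (\ref{E-Trans}) for a general $f$ vanishing on $B_*$. Off $B_*$, such sections have arbitrary 1-jets. The space of 1-jets at a point has dimension $4 > \dim C$, so a dimension count applies. Along $B_*$, the covector $df(x)$ is arbitrary in the conormal plane of $B_*$. This plane meets $C$ only in zero, because at the points of $B_* \setminus X$ the fiber of $C$ lies in the line spanned by $ds$. As a general $df$ does not vanish on $B_*$, we are done.
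\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Retr}(b)]
Let $k$ be the field of constants of $K$, and let $\oX$ be a smooth projective threefold with function field $K$, which exists by \cite{CP}. As in part (a), choose $X \subset \oX$ so that its normalization $Y$ in $L$ is \'etale over it, $U \subset \cO(Y)^{\times}$, $\Pic(Y) = 0$, and the prime divisors of $X$ define places in $V$. Apply Lemma \ref{L-Curves}; this preserves all these properties.

Let $k_r/k$ be the extension of degree $r$. The groups $H^0(Y_{\bar{k}},\mu_{\ell})$ and $H^1(Y_{\bar{k}},\mu_{\ell})$ are finite, and $\Pic(Y_{\bar{k}}) \otimes \Q$ is finite-dimensional. Choose a multiple $N$ of $\ell$ such that $\Fr^N$ acts trivially on these groups and on the geometric components of the curves $\pi^{-1}(B_H \cap X)$. Let $r \equiv 1 \pmod N$. Then $Y_{k_r}$ is integral, property (i) persists over $k_r$, and $\Pic(Y_{k_r}) \otimes \Q = 0$. Moreover, $H^1(Y,\mu_{\ell}) \to H^1(Y_{k_r},\mu_{\ell})$ is injective, and the two groups have the same order by the Hochschild-Serre spectral sequence. So $\Pic(Y_{k_r})[\ell] = 0$, and therefore
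$$\Pic(Y_{k_r}) \otimes \Z_{(\ell)} = 0 \quad \text{for all } r \equiv 1 \pmod N.$$

For a set $I$ of conjugacy classes of subgroups, put
$$B_I = \bigcup_{H \in I} B_H, \qquad X_I = X \setminus B_I, \qquad Y_I = \pi^{-1}(X_I), \qquad W_I = H^0(\oX,\mathcal{I}_{B_I}(e)).$$
These are data of the kind considered since \S\ref{S-Units}, and $Y_I$ has the same units and Picard group as $Y$ over every $k_r$. Fix $e$ large enough for all $I$. Replacing $k$ by $k_r$ for a large $r \equiv 1 \pmod N$, we can find a $k$-rational section $f_0$ as in Lemma \ref{L-Curves}(ii).

The family of surfaces attached to $I$ is obtained from the one attached to $\emptyset$ by restricting to $W_I$ and removing the constant family $\pi^{-1}(B_I \cap X)$. Hence $f_0$ lies in the set $S^+_I$ for {\it every} $I$. Let $\chi_I$ be the corresponding character $\chi_{f_0}$. For a curve, $\chi^{(2)}$ vanishes and $\chi^{(1)}$ is the permutation character on the irreducible components. So Lemma \ref{L-Perm} and additivity give
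$$\chi_I = \chi_{\emptyset} - \sum_{H \in I} \mathrm{Ind}_H^{\Gamma}\mathbf{1}.$$
By the same lemma, $\chi_{\emptyset} = \sum n_H\,\mathrm{Ind}_H^{\Gamma}\mathbf{1}$ with $n_H \in \Z$. Take $I = \{H : n_H \text{ is odd}\}$. Then all multiplicities in $\chi_I$ are even.

Lemma \ref{L-Cheb} now provides $r \equiv 1 \pmod N$ and $f \in S_I(k_r)$ to which Proposition \ref{P-Fin} applies over $k_r$. So the surface $E_f \subset (Y_I)_{k_r}$ has torsion Picard group. By Proposition \ref{P-Units} and Lemma \ref{L-Crit}, it defines a $(U,\ell)$-adapted place of $K' = Kk_r$, and this place lies above $V$.
\end{proof}

\section{Fields of small dimension: Proof of Theorem \ref{T-Sharp}}\label{S-Sharp}

For a global field $K$, the argument is classical. Take a Galois extension $L/K$ with group $(\Z/2\Z)^2$. By weak approximation and Krasner's lemma, there is a finite separable extension $K'/K$, linearly disjoint from $L$, such that all decomposition groups of $LK'/K'$ are cyclic. By Tate's formula \cite[\S11.4]{Ta}, the norm one torus of $LK'/K'$ has a Tate-Shafarevich group of order 2 with respect to all places. Its restriction of scalars to $K$ is the required torus.

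Now let $K$ have Kronecker dimension 2. Then $K$ is a finite separable extension of $K_0 = \F_p(x,y)$ or $K_0 = \Q(x)$. Fix a prime $\ell \neq \mathrm{char}\,K$ not dividing $[K:K_0]$. We claim that there are a finite separable extension $K'/K_0$ and a class $\beta \in \Br(K')$ of order $\ell$ that vanishes over $K'_w$ for every discrete valuation $w$ whose residue field is global.

In characteristic $p$, let $A$ be the product of an ordinary and a supersingular elliptic curve. Its second Betti number is 6 and its geometric Picard number is 2. So, over a large finite field $k$, the group $\Br(A)$ contains an element $\beta$ of order $\ell$. Put $K' = k(A)$. As $A$ is proper, $\beta$ is unramified at $w$, and its specialization to the residue field comes from the Brauer group of a smooth projective curve over a finite field. That group is zero, so $\beta$ vanishes over $K'_w$.

In characteristic 0, there is an elliptic curve $A$ over a number field $k$ whose Tate-Shafarevich group has an element of order $\ell$ (see \cite{CS}). Put $K' = k(A)$. Through the decomposition $\Br(A) = \Br(k) \oplus H^1(k,A)$, this element gives a class $\beta$ that vanishes in $\Br(A_{k_{\mathfrak{p}}})$ for all places $\mathfrak{p}$ of $k$. If $w$ is nontrivial on $k$, then $K'_w$ contains some $k_{\mathfrak{p}}$, and $\beta$ vanishes there. Otherwise, $w$ corresponds to a closed point of $A$. The value of $\beta$ at this point is everywhere locally trivial, hence zero. This proves the claim.

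Let $L'/K'$ be a finite separable extension splitting $\beta$, and set
$$T = \mathrm{R}_{K'/K_0}\big(\mathrm{R}_{L'/K'}(\Gm)/\Gm\big).$$
For every extension $F/K_0$, the group $H^1(F,T)$ embeds functorially into $\Br(K' \otimes_{K_0} F)$, and $\beta$ comes from $H^1(K_0,T)$. Its image in $H^1(K,T)$ is nonzero because $\ell \nmid [K:K_0]$. Every divisorial place of $K$ has a global residue field, so by the claim this image lies in $\Sha^1(T_K,V)$. \hfill $\Box$

\begin{remark}\label{R-Open}
It is natural to expect Theorem \ref{T-Main} to hold for all fields of Kronecker dimension $\geq 3$. The missing case is that of surfaces over number fields. There the hypersurface sections are curves, and our method would require control of the Mordell-Weil ranks of their Jacobians, which we do not have. We also leave open Theorem \ref{T-Disc} for threefolds over finite fields, since Theorem \ref{T-Retr}(b) treats only one prime at a time.
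\end{remark}

\end{document}
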